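\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\calI}{\mathcal I}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calT}{\mathcal T}
\newcommand{\calZ}{\mathcal Z}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\legendre}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\newcommand{\defi}[1]{\textsf{#1}}
\renewcommand{\theenumi}{\roman{enumi}}

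\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Elliptic curves with maximal Galois image and prescribed small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $0\leq r\leq 4$, we prove that infinitely many elliptic curves $E$ over $\QQ$ satisfy $E(\QQ)\cong\ZZ^r$ and have adelic Galois image as large as possible. Such curves admit no descent by isogeny, and their $2$-Selmer groups involve the class group of a cubic field. We control this class group by the geometry of numbers, and we control the remaining bad primes with a theorem of Tao and Ziegler on polynomial patterns in the primes. For $r=2$, $3$ and $4$, almost every pure cubic field is generated by a $2$-torsion point of such a curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$. The Galois action on its torsion points gives a representation with values in $\GL_2(\widehat\ZZ)$. Serre \cite{Ser72} observed that the image always has index at least $2$, and $E$ is called a \defi{Serre curve} when the index equals $2$. A Serre curve has no rational isogeny of prime degree, and so $E(\QQ)$ is torsion-free. Jones \cite{Jon10} proved that almost all elliptic curves over $\QQ$, ordered by height, are Serre curves.

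Zywina \cite{Zyw26} has shown that each of the ranks $0\leq r\leq 4$ occurs infinitely often over every number field. His curves have a rational point of order $2$, and his upper bounds for their ranks depend on it. We show that over $\QQ$ the same ranks occur among curves at the opposite extreme.

\begin{thm}\label{T:main}
For each integer $0\leq r\leq 4$, there are infinitely many Serre curves $E$ over $\QQ$, with pairwise distinct $j$-invariants, such that $E(\QQ)\cong\ZZ^r$.
\end{thm}

The cases $r=0$ and $r=1$ are known, cf.~\S\ref{SS:earlier}. The others follow from a more precise statement.

\begin{thm}\label{T:density}
Let $r\in\{2,3,4\}$. For all integers $T$ outside a set of density $0$, there is a Serre curve $E$ over $\QQ$ such that
\[
\QQ(E[2])=\QQ(\sqrt{-3},\sqrt[3]{T}),\qquad E(\QQ)\cong\ZZ^r\qquad\text{and}\qquad \Sha(E/\QQ)[2^\infty]=0.
\]
\end{thm}

One reason to work without isogenies is that the families of largest known rank, such as those of Elkies \cite{Elk26}, have none. A $2$-descent on the fibers of such a family runs into the $2$-torsion in the class group of a varying cubic field, which genus theory does not describe. We overcome this difficulty for certain elliptic surfaces whose $2$-torsion generates a pure cubic extension. The method has limits: we work only over $\QQ$, the discriminant of each of our curves is $-3$ times a square, and we do not reach Elkies' families or any rank above $4$.

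\subsection{Earlier results}\label{SS:earlier}

A positive proportion of elliptic curves over $\QQ$ have rank $0$ by Bhargava and Shankar \cite{BS15b}, and a positive proportion have rank $1$ by Bhargava and Skinner \cite{BSk14}. Together with \cite{Jon10}, these results give Theorem~\ref{T:main} for $r\leq 1$. Curves of rank at least $2$ are expected to have density $0$, so this argument should go no further.

That rank $2$ occurs infinitely often over $\QQ$ was first proved in \cite{Zyw25}, and ranks $3$ and $4$ were obtained in \cite{Zyw26}. Achenjang and Woo \cite{AW26} have found infinitely many quadratic twists of rank $2$ for certain curves. Savoie \cite{Sav26} has found infinitely many curves over $\QQ(i)$ of ranks $4$ and $6$ with $j$-invariant $1728$. These papers combine an explicit descent with a theorem on simultaneous prime values. As far as we know, every infinite family of exact rank at least $2$ in the literature consists of curves with a rational isogeny of prime degree.

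We borrow several ideas. The plan of specializing an elliptic surface at parameters where its bad fibers contribute primes is that of \cite{Zyw25,Zyw26}. Lowering a Selmer rank one auxiliary prime at a time is due to Mazur and Rubin \cite{MR10}. Our count in \S\ref{SS:count} uses self-adjoint operators as in \cite{BG13} and reduction theory as in \cite{BS15a}. The use of the circle method to count such orbits on a quadric is due to Ruth \cite{Rut13} and was developed in \cite{Alp21,ABS22}. Finally, the idea of applying Schinzel's hypothesis to almost all members of a family comes from Skorobogatov and Sofos \cite{SS23}.

\subsection{Overview}

The strategy is explained informally in \S\ref{S:ideas}, and \S\ref{S:background} collects the facts on $2$-descent that we use. In \S\ref{S:general}, we state a bound for Selmer groups in a class of families; it is proved in \S\ref{S:proof of general}. In \S\ref{S:proof of main}, we give three families with enough rational points to determine the rank.

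\subsection{Notation}

We write $v_p$ for the $p$-adic valuation, and also for its extension to the maximal unramified extension of $\QQ_p$. A property holds for \defi{almost all} members of a set of integers if the members for which it fails have natural density $0$ in $\ZZ$. Let $\chi$ be the quadratic Dirichlet character modulo $28$ with $\chi(p)=\legendre{7}{p}$ for primes $p\nmid 14$. It satisfies $\chi(-1)=1$.

\section{Ideas and motivation}\label{S:ideas}

Nothing in this section is needed for the proofs. Let $A=\QQ(\theta)$ be a cubic field with $\theta^3=-T$. The curves
\[
y^2=\Nm_{A/\QQ}(x-u\theta-v\theta^2),\qquad u,v\in\ZZ,
\]
all have the same $2$-torsion. Their bad primes divide $6T$ or the norm of $u-v\theta$. We arrange that
\[
u-v\theta=(z_1-\theta)\cdots(z_k-\theta)
\]
with integers $z_i$, so that this norm is $\prod_i(T+z_i^3)$. Suppose that each $T+z_i^3$ is prime. Each of these $k$ primes adds at most $1$ to the dimension of the $2$-Selmer group. What remains is an auxiliary Selmer group that is closely related to the class group of $A$. If the auxiliary group is trivial and the curve has $k$ independent points, then its rank is $k$.

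We thus need two conditions to hold at once. The geometry of numbers describes the auxiliary group for most $T$, but it says nothing about a sparse set of $T$ defined by primality. The point of using \emph{pure} cubic fields is that our families are homogeneous: we may take $z_i=c_is^2$ with fixed $c_i$ and vary $s$ \emph{without changing the field}. A theorem of Tao and Ziegler implies that for almost all $T$ without a local obstruction, some $s$ makes all the numbers $T+c_i^3s^6$ prime. So primality costs only a set of $T$ of density $0$.

It remains to make the auxiliary group trivial. Replacing $T$ by $-q^3T$, with $q$ prime, does not change $A$ either, but it changes the local condition at $q$. This shrinks the auxiliary group whenever one of its elements is nontrivial at $q$. A lattice point count shows that for most $T$ such a prime $q$ can be found in a fixed finite set. Since $q$ is bounded, sets of density $0$ remain negligible under the substitution, and we can iterate.

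For rank $4$ we need integers $c_1,\dots,c_4$ with $\sum_{i<j}c_ic_j=0$ such that the sum of any three is a square. Calling these squares $w_i^2$, the condition becomes
\[
3(w_1^4+w_2^4+w_3^4+w_4^4)=(w_1^2+w_2^2+w_3^2+w_4^2)^2.
\]
This is the classical relation between the side of an equilateral triangle and the distances from a point of its plane to the vertices. We use the well-known solution $(57,65,73,112)$.

\section{Background on descent}\label{S:background}

\subsection{$2$-descent}

See \cite{Sch95} for the following facts. Let $K$ be a field of characteristic $0$ and let $A$ be a cubic \'etale $K$-algebra with norm $\Nm$. Define
\[
H(A):=\ker\big(\Nm\colon A^\times/(A^\times)^2\to K^\times/(K^\times)^2\big).
\]
A generator $\alpha$ of the algebra $A$ gives an elliptic curve $E_\alpha\colon y^2=\Nm(x-\alpha)$. The group $H^1(K,E_\alpha[2])$ is isomorphic to $H(A)$, and the connecting map becomes an injective homomorphism
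\[
\delta\colon E_\alpha(K)/2E_\alpha(K)\hookrightarrow H(A)
\]
that sends $(x,y)$ to $x-\alpha$ when $y\neq0$.

Now take $K=\QQ$. For a prime $p$, put $A_p:=A\otimes\QQ_p$. For a generator $\alpha$ of $A_p$, let $\calI_p(\alpha)\subseteq H(A_p)$ be the image of $E_\alpha(\QQ_p)$. Our algebras will satisfy $A\otimes\RR\cong\RR\times\CC$, so that $H(A\otimes\RR)=1$. The $2$-Selmer group $\Sel_2(E_\alpha)$ then consists of the $\xi\in H(A)$ that lie in $\calI_p(\alpha)$ for all $p$. We have
\begin{equation}\label{E:descent}
\Sel_2(E_\alpha)/\delta(E_\alpha(\QQ))\cong\Sha(E_\alpha/\QQ)[2].
\end{equation}
If $A$ is a field, then the rank of $E_\alpha(\QQ)$ is $\dim_{\FF_2}\delta(E_\alpha(\QQ))$.

For odd $p$, a square class of $A_p$ is \defi{unramified} if its valuation in each field factor is even. For any $p$, let $\langle\,,\,\rangle_p$ be the product of the quadratic Hilbert symbols of the field factors of $A_p$. Unramified classes pair trivially. Hilbert reciprocity gives $\prod_p\langle\xi,\xi'\rangle_p=1$ for $\xi,\xi'\in H(A)$.

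\begin{lemma}\label{L:images}
\begin{enumerate}
\item\label{L:images i} The pairing $\langle\,,\,\rangle_p$ is trivial on $\calI_p(\alpha)\times\calI_p(\alpha)$.
\item\label{L:images ii} The group $\calI_p(\alpha)$ is a locally constant function of the generator $\alpha\in A_p$. It does not change when $\alpha$ is multiplied by a square in $\QQ_p^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $2E_\alpha(\QQ_p)$ is open, any two classes in $\calI_p(\alpha)$ have invertible representatives $a=x-\alpha$ and $b=x'-\alpha$ with $c:=x-x'\in\QQ_p^\times$. As $a/c+(-b/c)=1$, we have
\[
1=\langle a/c,-b/c\rangle_p=\langle a,b\rangle_p\langle a,-c\rangle_p\langle c,b\rangle_p\langle c,-c\rangle_p.
\]
The last factor is trivial, and the two middle factors are trivial because $a$ and $b$ have square norm. This proves (\ref{L:images i}).

If $\alpha'$ is close to $\alpha$, then $x-\alpha'$ is in the square class of $x-\alpha$. In particular its norm is a square, so it comes from a point of $E_{\alpha'}$. Hence $\calI_p(\alpha)\subseteq\calI_p(\alpha')$ for $\alpha'$ near $\alpha$. Equality holds because the order $|E_\alpha(\QQ_p)[2]|/|2|_p$ of $\calI_p(\alpha)$ depends only on $A_p$. The last assertion follows by rescaling $x$.
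\end{proof}

\subsection{Pure cubic case}

For $T\neq0$, define $A_T:=\QQ[\theta]/(\theta^3+T)$. When $\alpha=u\theta+v\theta^2$, the curve $E_\alpha$ is
\begin{equation}\label{E:model}
y^2=x^3+3Tuv\,x+Tu^3-T^2v^3.
\end{equation}
We have $\Nm(u-v\theta)=u^3+Tv^3$, and the model has invariants
\begin{equation}\label{E:invariants}
\Delta=-432\,T^2(u^3+Tv^3)^2\qquad\text{and}\qquad j=\frac{6912\,Tu^3v^3}{(u^3+Tv^3)^2}.
\end{equation}
Let $\theta_1,\theta_2,\theta_3$ be the conjugates of $\theta$, in any order, and let $\alpha_1,\alpha_2,\alpha_3$ be the corresponding conjugates of $\alpha$. Then
\begin{equation}\label{E:differences}
\alpha_2-\alpha_3=(\theta_2-\theta_3)(u-v\theta_1).
\end{equation}

\subsection{Some local computations}

\begin{lemma}\label{L:local}
Let $T,u,v$ be integers with $\Delta\neq0$, let $A=A_T$, and let $p\geq5$ be a prime.
\begin{enumerate}
\item\label{L:local i} If $p\nmid\Delta$, then every class in $\calI_p(\alpha)$ is unramified.
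\item\label{L:local ii} Suppose that $p\nmid T$ and that $u-v\theta_2$ and $u-v\theta_3$ are $p$-adic units. Then the valuations of the three conjugates of a class in $\calI_p(\alpha)$ are $(0,0,0)$ or $(0,1,1)$ modulo $2$.
\item\label{L:local iii} If $v_p(T)=1$, then $H(A_p)=1$.
\item\label{L:local iv} If $v_p(T)=3$ and $p\nmid u$, then the only unramified class in $\calI_p(\alpha)$ is $1$.
\item\label{L:local v} Suppose that $p\nmid T$ and $p\equiv2\pmod3$. If $\xi\in H(A_p)$ is unramified and nontrivial, then every $\xi'\in H(A_p)$ with $\langle\xi,\xi'\rangle_p=1$ is unramified.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $(x,y)\in E_\alpha(\QQ_p)$ with $y\neq0$. Suppose that $p\nmid T$ and that $\alpha_1$ is congruent to neither $\alpha_2$ nor $\alpha_3$. We claim that $v_p(x-\alpha_1)$ is even. If it is negative, then the three factors of $y^2=\prod_i(x-\alpha_i)$ have the same valuation. If it is positive, then the other two factors are units. The claim follows, and with (\ref{E:differences}) it gives (\ref{L:local i}) and (\ref{L:local ii}).

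In (\ref{L:local iii}), $A_p$ is a cubic field. The map $\QQ_p^\times/(\QQ_p^\times)^2\to A_p^\times/(A_p^\times)^2$ is then an injection between groups of order $4$, and the norm is its inverse.

In (\ref{L:local iv}), the algebra $A_p$ is unramified, and the $\alpha_i/p$ are integral with distinct reductions. If $v_p(x)\geq1$, then at least two of the $x-\alpha_i$ have valuation $1$. If $v_p(x)\leq0$, then $x-\alpha$ is $x$ times a square, and taking norms shows that $x$ is a square.

In (\ref{L:local v}), $A_p$ is the product of $\QQ_p$ and its unramified quadratic extension. The norm condition shows that $\xi$ is a nonsquare in both factors, and that $\xi'$ has even valuation in the first. So $\langle\xi,\xi'\rangle_p=(-1)^e$, where $e$ is the valuation of $\xi'$ in the second factor.
\end{proof}

\section{General theorem}\label{S:general}

Fix an integer $k\geq3$ and distinct nonzero integers $c_1,\dots,c_k$ with the following property:
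\begin{equation}\label{E:gap}
\text{the coefficient of $X^n$ in $\textstyle\prod_{i=1}^k(c_i-X)$ is $0$ whenever $n\equiv2\pmod 3$.}
\end{equation}
Put $z_i:=c_is^2$. By (\ref{E:gap}), there are unique polynomials $u,v\in\ZZ[T,s^2]$ such that
\begin{equation}\label{E:uv}
u-v\theta=\prod_{i=1}^k(z_i-\theta)
\end{equation}
modulo the relation $\theta^3=-T$. Taking norms gives $u^3+Tv^3=\prod_i(T+z_i^3)$. Let $\alpha_{T,s}:=u\theta+v\theta^2$, and let $E_{T,s}$ be the curve (\ref{E:model}). Define
\[
\eta_i:=\theta^2+z_i\theta+z_i^2=\frac{T+z_i^3}{z_i-\theta}.
\]
The norm of $\eta_i$ is $(T+z_i^3)^2$, so $\eta_i$ gives a class in $H(A_T)$ whenever $E_{T,s}$ is nonsingular.

We say that a pair of integers $(T,s)$, with $T$ not a cube, is \defi{good} if the following hold:
\begin{itemize}
\item[(a)] For each $i$ there is a prime $p_i$ with $\chi(p_i)=-1$ that divides $T+z_i^3$ exactly once and does not divide $6T\prod_{j\neq i}(T+z_j^3)$.
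\item[(b)] The group $\Sel_2(E_{T,s})$ is contained in the subgroup of $H(A_T)$ generated by $\eta_1,\dots,\eta_k$.
\item[(c)] The curve $E_{T,s}$ is a Serre curve.
\end{itemize}
The condition on $\chi$ will be used only for rank $2$.

Assume (a), and order the $p_i$-adic conjugates of $\theta$ so that $\theta_1\equiv z_i$. Then
\begin{equation}\label{E:eta valuations}
\text{the conjugates of $\eta_i$ have valuations $(0,1,1)$ at $p_i$, and $\eta_j$ is a unit at $p_i$ for $j\neq i$.}
\end{equation}
In particular, $\eta_1,\dots,\eta_k$ are independent in $H(A_T)$.

\begin{thm}\label{T:general}
For almost all integers $T$, there are integers $d$ and $s$ such that $(d^3T,s)$ is good.
\end{thm}

\section{Proof of Theorem~\ref{T:general}}\label{S:proof of general}

\subsection{An auxiliary Selmer group}

A \defi{type} is a triple $\tau=(S_0,S_1,D)$ as follows. The sets $S_0$ and $S_1$ are finite disjoint sets of primes, and $S_0$ contains every prime that is at most $6k$ or divides $c_1\cdots c_k$. The integer $D$ is positive and has all its prime factors in $S_0$. Write $S:=S_0\cup S_1$. Let $\calT_\tau$ be the set of integers
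\[
T=D\cdot\prod_{p\in S_1}p^3\cdot T_1
\]
such that $T_1\neq\pm1$ is squarefree, $T_1$ has no prime factor in $S$, and $\chi(T/D)=-1$. Both signs of $T$ are allowed. Put $s_p:=0$ for $p\in S_0$ and $s_p:=1$ for $p\in S_1$. Note that $E_{T,s_p}$ is nonsingular for $T\in\calT_\tau$.

\begin{lemma}\label{L:W}
There is a positive multiple $W$ of $56D$, whose set of prime factors is $S$, with the following property. If $T\in\calT_\tau$, $p\in S$ and $s\in s_p+W\ZZ_p$, then $\calI_p(\alpha_{T,s})=\calI_p(\alpha_{T,s_p})$ and every $\eta_i$ is a square in $A_T\otimes\QQ_p$.
\end{lemma}
\begin{proof}
Fix $p\in S$. The valuation $v_p(T)$ is determined by $\tau$. So $T=\mu^3T_*$, with $\mu\in\ZZ_p^\times$ and $T_*$ in a finite set. Substituting $\theta=\mu\theta_*$ makes $\alpha_{T,s}$ and $\eta_i$ continuous functions of $(\mu,s)$ with values in a fixed algebra. At $s=s_p$, the element $\alpha_{T,s}$ is a generator and $\eta_i$ is an invertible square. Indeed, $\eta_i=\theta^2$ if $p\in S_0$, and $\eta_i\equiv c_i^2\pmod p$ if $p\in S_1$. The lemma now follows from Lemma~\ref{L:images}(\ref{L:images ii}) and the compactness of $\ZZ_p^\times$.
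\end{proof}

Fix such an integer $W$ for each type. For $T\in\calT_\tau$, let $U_\tau(T)$ be the finite group of classes in $H(A_T)$ that are unramified at all $p\notin S$. Define
\[
\Sel_\tau(T):=\{\xi\in U_\tau(T):\ \xi\in\calI_p(\alpha_{T,s_p})\text{ for all }p\in S\}.
\]

\subsection{Counting unramified classes}\label{SS:count}

\begin{prop}\label{P:count}
Fix a type $\tau$ and $\epsilon>0$. There is a finite set $\calQ$ of primes $q\equiv-1\pmod W$ such that the map
\[
U_\tau(T)\to\prod_{q\in\calQ}H(A_T\otimes\QQ_q)
\]
is injective for all $T\in\calT_\tau$ outside a set of upper density at most $\epsilon$.
\end{prop}
\begin{proof}
\emph{Step 1: lattices and operators.}
Take $T\in\calT_\tau$ and an element $\xi\in A_T^\times$ representing a nontrivial class of $U_\tau(T)$. Let $\OO$ be the ring of integers of $A_T$. The order $\ZZ[\theta]$ has discriminant $-27T^2$ and is maximal away from $S$. Its index in $\OO$ therefore divides $R:=3D\prod_{p\in S_1}p^3$.

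Write $\xi\OO=\mathfrak b\mathfrak a^{-2}$, where $\mathfrak a$ is a fractional ideal and $\mathfrak b$ is an integral ideal dividing $\prod_{p\in S}p$. Let $\lambda\colon A_T\to\QQ$ be the coefficient of $\theta^2$ in the basis $1,\theta,\theta^2$. The symmetric bilinear form
\[
(x,y):=R\,\lambda(\xi xy)
\]
is integral on $\mathfrak a$. The form $\lambda(xy)$ has determinant $-1$ on $\ZZ[\theta]$, so our form has determinant
\[
-R^3\Nm(\xi)\Nm(\mathfrak a)^2/[\OO:\ZZ[\theta]]^2=-R^3\Nm(\mathfrak b)/[\OO:\ZZ[\theta]]^2
\]
on $\mathfrak a$. This integer is bounded in terms of $\tau$, has no prime factor outside $S$, and lies in $-R(\QQ^\times)^2$. Hence $\mathfrak a$ is isometric to one of finitely many ternary lattices. It suffices to treat the pairs $(T,\xi)$ giving one such lattice $L$, since we may take the union of the resulting sets $\calQ$.

Let $V$ be the lattice of self-adjoint endomorphisms of $L$ with trace $0$. It has rank $5$, and $\Theta\mapsto\Tr(\Theta^2)$ is a nondegenerate quadratic form on it. Multiplication by $\theta$ gives an element $\Theta\in V$ with characteristic polynomial $X^3+T$. So $\Theta$ determines $T$, and $\Tr(\Theta^2)=0$. We may replace $\Theta$ by any conjugate under $\Gamma:=\SO(L)$. We also have:
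\begin{equation}\label{E:no zero}
\text{no nonzero $x\in L\otimes\QQ$ satisfies $(x,x)=(\Theta x,x)=0$.}
\end{equation}
Indeed, for such an $x$ the element $\xi x^2$ would be a rational number. Its cube $\Nm(\xi x^2)$ is a square, so $\xi$ would be a square.

\emph{Step 2: reduction theory.}
Consider those $T$ with $|T|\leq B^3$. We claim that there is a constant $C$, depending only on $\tau$, $L$ and $\epsilon$, such that after discarding at most $\epsilon B^3/2$ values of $T$, each $\Theta$ has a $\Gamma$-conjugate of size at most $CB$. Size is measured by the maximum norm in a fixed basis of $V$.

The element $\xi$ is a square in $A_T\otimes\RR$. After rescaling $\theta$, we find that the pairs $(L\otimes\RR,\,T^{-1/3}\Theta)$ are all isomorphic. So there is a fixed $\Theta_0\in V\otimes\RR$ such that $\Theta=T^{1/3}g\Theta_0g^{-1}$ for some $g\in\SO(L\otimes\RR)$. If $L\otimes\QQ$ is anisotropic, then $\Gamma$ is cocompact and the claim follows.

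Suppose that $L\otimes\QQ$ is isotropic. A parametrization $x(X,Y)$ of the conic $(x,x)=0$ identifies the special orthogonal group with $\PGL_2$, and $\Gamma$ is then commensurable with $\PGL_2(\ZZ)$. The map $\Theta\mapsto(\Theta x(X,Y),x(X,Y))$ is an equivariant isomorphism from $V\otimes\QQ$ to the space of binary quartic forms
\[
f=aX^4+bX^3Y+cX^2Y^2+dXY^3+eY^4.
\]
Scale it so that $V$ maps to integral forms. The invariant quadratic form on this space is unique up to a scalar, so $\Tr(\Theta^2)=0$ becomes
\begin{equation}\label{E:cone}
12ae-3bd+c^2=0.
\end{equation}
By (\ref{E:no zero}), $f$ has no rational zero. In particular, $ae\neq0$ for $f$ and all equivalent forms.

By Gauss's reduction theory, $g$ is the product of an element of $\PGL_2(\ZZ)$, a matrix $\operatorname{diag}(t^{-1},t)$ with $t\in\{1,2,4,\dots\}$, and an element of a fixed compact set. So $f$ is $\PGL_2(\ZZ)$-equivalent to a form with
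\begin{equation}\label{E:box}
a\ll Bt^{-4},\quad b\ll Bt^{-2},\quad c\ll B,\quad d\ll Bt^2,\quad e\ll Bt^4.
\end{equation}
As $a\neq0$, we have $t^4\ll B$. The substitutions $X\mapsto X+hY$ with $1\leq h\leq t^2$ give $t^2$ distinct equivalent forms that satisfy (\ref{E:box}) with larger constants.

We now show that there are $O(B^3)$ integral solutions of (\ref{E:cone}) and (\ref{E:box}) with $ae\neq0$. Those with $b=0$ number $O(B^{2+1/4}t^2)=O(B^3)$ by the divisor bound. Fix nonzero $a$ and $b$, and let $m=\gcd(a,b)$. Then $m\mid c^2$, which leaves $O(Bm^{-1/2})$ values of $c$. Given $c$, the pair $(d,e)$ is determined up to a multiple of $(4a,b)/\gcd(4a,b)$. The number of such pairs is
\[
\ll m\min\big(Bt^2/|a|,\,Bt^4/|b|\big)\leq mBt^3|ab|^{-1/2}.
\]
Summing over $a$ and $b$ gives a total
\[
\ll\sum_{m\geq1}B^2t^3m^{1/2}\cdot\frac{(Bt^{-4})^{1/2}}{m}\cdot\frac{(Bt^{-2})^{1/2}}{m}\ll B^3.
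\]

Each $t$ thus accounts for $O(B^3/t^2)$ equivalence classes, and each class determines $T$. Choose $t_0$ so that the $t>t_0$ account for at most $\epsilon B^3/2$ values of $T$. When $t\leq t_0$, the operator $\Theta$ has a $\PGL_2(\ZZ)$-conjugate of size $O(t_0^4B)$. By commensurability, it also has a $\Gamma$-conjugate of size $O(t_0^4B)$. This proves the claim.

\emph{Step 3: a congruence condition.}
Let $q\equiv-1\pmod W$ be prime. Then $q\notin S$ and $q\equiv2\pmod3$. For $\bar T\in\FF_q^\times$, the algebra $\bar A=\FF_q[\theta]/(\theta^3+\bar T)$ is isomorphic to $\FF_q\times\FF_{q^2}$. It has a unique nontrivial square class $\nu$ of square norm. The form $R\lambda(\nu xy)$ on $\bar A$ has the same determinant as $L/qL$ up to squares, so the two spaces are isometric. Transport multiplication by $\theta$ through all isometries between them. The orthogonal group has order $2q(q^2-1)$ and the stabilizer $\bar A^\times[2]$ has order $4$, so we obtain $q(q^2-1)/2$ elements of $V/qV$. Let $\Omega_q$ be the union of these sets over all $\bar T\in\FF_q^\times$. It is $\Gamma$-stable, and it consists of
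\[
|\Omega_q|=\tfrac12\,q(q-1)(q^2-1)
\]
nonzero solutions of $\Tr(\Theta^2)\equiv0\pmod q$.

Suppose that $\xi$ is a square in $A_T\otimes\QQ_q$. We claim that $\Theta\bmod q\notin\Omega_q$. This is clear if $q\mid T$. Otherwise, $\mathfrak a/q\mathfrak a$ is isomorphic as an $\bar A$-module with a bilinear form to $\bar A$ with the form $R\lambda(xy)$. This is not isomorphic to $\bar A$ with the form $R\lambda(\nu xy)$, because $\nu$ is not a square.

\emph{Step 4: the sieve.}
For a nondegenerate integral quadratic form in five variables, the circle method shows that the number of zeros of size at most $B$, subject to fixed congruence conditions, is $(\sigma_\infty\prod_p\sigma_p+o(1))B^3$. Here $\sigma_\infty$ is the real density of zeros, and $\sigma_p$ is the $p$-adic density of zeros satisfying the congruence conditions; see \cite{Bir62} and \cite[Theorem~1.2]{BHB17}.

The form $\Tr(\Theta^2)$ is nondegenerate modulo $q$, so its unrestricted $q$-adic density is $(1-q^{-4})/(1-q^{-3})$. Excluding $\Omega_q$ subtracts $|\Omega_q|/q^4$, which multiplies the density by a factor less than $2/3$. So for a finite set $\calQ$ of such primes, the number of zeros of size at most $CB$ that avoid $\Omega_q$ for all $q\in\calQ$ is at most
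\[
\big(C'(2/3)^{|\calQ|}+o(1)\big)B^3,
\]
where $C'$ does not depend on $\calQ$. By Steps 2 and 3, it suffices to choose $\calQ$ with $C'(2/3)^{|\calQ|}<\epsilon/2$.
\end{proof}

\subsection{Choice of primes}

The primes supplied by Proposition~\ref{P:count} can be used to shrink the auxiliary group.

\begin{lemma}\label{L:lower}
Let $\tau=(S_0,S_1,D)$ be a type, let $T\in\calT_\tau$, and let $q\equiv-1\pmod W$ be prime. Suppose that some $\xi\in\Sel_\tau(T)$ is nontrivial in $H(A_T\otimes\QQ_q)$. Put $\tau':=(S_0,S_1\cup\{q\},D)$ and $T':=-q^3T$. Then $T'\in\calT_{\tau'}$ and
\[
\dim_{\FF_2}\Sel_{\tau'}(T')<\dim_{\FF_2}\Sel_\tau(T).
\]
\end{lemma}
\begin{proof}
Put $d:=-q$, so that $d\equiv1\pmod W$. We have $\chi(d)=1$, and $q\nmid T$ by Lemma~\ref{L:local}(\ref{L:local iii}). Hence $T'\in\calT_{\tau'}$. Identify $A_{T'}$ with $A_T$ by sending its generator to $d\theta$.

For $p\in S$, the integer $d$ has a square root in $\ZZ_p^\times$, which we take in $1+W\ZZ_p$ when $p\in S_1$. The homogeneity of (\ref{E:uv}) gives
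\[
\alpha_{T',s_p}=d^{k+1}\alpha_{T,s_p/\sqrt d}.
\]
By Lemmas~\ref{L:images}(\ref{L:images ii}) and \ref{L:W}, the two auxiliary groups therefore have the same local condition at every $p\in S$.

Take $\xi'\in\Sel_{\tau'}(T')$. We have $\langle\xi,\xi'\rangle_p=1$ for $p\in S$ by Lemma~\ref{L:images}(\ref{L:images i}). The same holds for $p\notin S\cup\{q\}$, where both classes are unramified. Reciprocity gives $\langle\xi,\xi'\rangle_q=1$, so $\xi'$ is unramified at $q$ by Lemma~\ref{L:local}(\ref{L:local v}). But $\xi'$ lies in $\calI_q(\alpha_{T',1})$, and $u(T',1)\equiv c_1\cdots c_k\not\equiv0\pmod q$. Lemma~\ref{L:local}(\ref{L:local iv}) shows that $\xi'$ is trivial at $q$. Thus $\Sel_{\tau'}(T')$ is a subgroup of $\Sel_\tau(T)$ that does not contain $\xi$.
\end{proof}

\subsection{The Galois image}

We use the following criterion of Jones \cite{Jon15}; see also \cite[\S1]{BJ16}. An elliptic curve over $\QQ$ is a Serre curve if its mod $\ell$ representation is surjective for all primes $\ell\geq5$ and the image of its mod $36$ representation has the same commutator subgroup as $\GL_2(\ZZ/36\ZZ)$.

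\begin{lemma}\label{L:Serre}
There is a thin set $\calZ\subseteq\QQ^2$ such that every pair of integers $(T,s)\notin\calZ$ satisfying condition \textup{(a)} of \S\ref{S:general} also satisfies condition \textup{(c)}.
\end{lemma}
\begin{proof}
First consider $E_{T,1}$ over $\CC(T)$. The polynomial $u^3+Tv^3$ has the simple nonzero roots $-c_i^3$, so neither $u$ nor $v$ vanishes at them. By (\ref{E:invariants}), we have $j=6912h/(1+h)^2$ with $h=Tv^3/u^3$. The order of $h$ at $\infty$ is not divisible by $3$, so $j$ vanishes at $\infty$. Thus $j$ is nonconstant and all its poles have order $2$.

Let $\Gamma\subseteq\SL_2(\ZZ)$ be the monodromy group. The map $j$ factors through the modular curve of $\pm\Gamma$, so the width of every cusp of that curve divides $2$. Hence $\pm\Gamma$ contains all conjugates of $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, and so it contains $\Gamma(2)$. Its image modulo $2$ is the Galois group of $X^3+T$ over $\CC(T)$. Therefore $\pm\Gamma$ is the kernel of the sign character $\sgn$ coming from $\GL_2(\FF_2)\cong S_3$.

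Let $N:=36\prod_{5\leq\ell\leq163}\ell$, the product being over primes. Let $G\subseteq\GL_2(\ZZ/N\ZZ)$ be the Galois image of $E_{T,s}$ over $\QQ(T,s)$. Then $\det G=(\ZZ/N\ZZ)^\times$, and $\pm G$ contains every $g$ with $\det g=\sgn g=1$. Since $\Delta$ is $-3$ times a square, it follows that
\[
\pm G=\Big\{g:\ \sgn g=\legendre{\det g}{3}\Big\}.
\]
In particular, $G$ surjects onto $\GL_2(\FF_\ell)$ for $5\leq\ell\leq163$. Put $G_m:=\GL_2(\ZZ/m\ZZ)$. The image of $\pm G$ in $G_4\times G_9$ surjects onto both factors and contains $K_4\times K_9$, where $K_m$ has index $2$ in $G_m$. Its commutator subgroup therefore contains $[K_4,G_4]\times[K_9,G_9]$. We have $[K_m,G_m]=[G_m,G_m]$ because $G_m/K_m$ is cyclic. So $G$ satisfies the condition modulo $36$ in the criterion.

By Hilbert's irreducibility theorem, the mod $N$ image of the specialization $E_{T,s}$ is conjugate to $G$ for all $(T,s)$ outside a thin set $\calZ$. It remains to treat a prime $\ell>163$, assuming (a). The module $E_{T,s}[\ell]$ is irreducible by Mazur's theorem \cite{Maz78}. Choose $p_i\neq\ell$. This prime divides $u^3+Tv^3$ exactly once and does not divide $6T$. So $p_i\nmid uv$ and $v_{p_i}(j)=-2$. By the theory of the Tate curve, the mod $\ell$ image has an element of order $\ell$. It then contains $\SL_2(\FF_\ell)$ by \cite[Proposition~15]{Ser72}, and hence equals $\GL_2(\FF_\ell)$.
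\end{proof}

\subsection{Prime values}

Let $\Lambda$ be the von Mangoldt function, extended by $0$ to the nonpositive integers. For a prime $p$, put $\Lambda_p(n):=p/(p-1)$ if $p\nmid n$ and $\Lambda_p(n):=0$ otherwise. We write $\EE$ for an average and $[N]$ for $\{1,\dots,N\}$.

\begin{thm}[Tao--Ziegler {\cite[Theorem~1.3]{TZ18}}]\label{T:TZ}
Let $P_1,\dots,P_k\in\ZZ[m_1,\dots,m_h]$ have degree at most $e$, and suppose that their homogeneous parts of degree $e$ are pairwise distinct. If $M/N^{1/e}$ tends to $0$ sufficiently slowly as $N\to\infty$, then
\[
\EE_{n\in[N],\,m\in[M]^h}\prod_{i=1}^k\Lambda(n+P_i(m))=\prod_p\Big(\EE_{n\in\FF_p,\,m\in\FF_p^h}\prod_{i=1}^k\Lambda_p(n+P_i(m))\Big)+o(1).
\]
\end{thm}

We need a version in which $n$ is held fixed.

\begin{prop}\label{P:primes}
Let $P_1,\dots,P_k\in\ZZ[m]$ have degree $e\geq1$ and distinct leading coefficients, and let $\calZ\subseteq\QQ^2$ be thin. Call a positive integer $n$ \defi{admissible} if no prime divides $\prod_i(n+P_i(m))$ for every integer $m$. Then for almost all admissible $n$, there is an $m\geq1$ with $(n,m)\notin\calZ$ such that all the $n+P_i(m)$ are prime.
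\end{prop}
\begin{proof}
Define
\[
F_N(n):=\EE_{m\in[M]}\prod_i\Lambda(n+P_i(m))\qquad\text{and}\qquad Y_p(n):=\EE_{m\in\FF_p}\prod_i\Lambda_p(n+P_i(m)).
\]
We regard the $Y_p$ as independent random variables on $\widehat\ZZ$. For each $h\geq1$, Theorem~\ref{T:TZ} applies to the $hk$ polynomials $P_i(m_j)$ with $1\leq j\leq h$. By a diagonal argument, we can choose a single function $M=o(N^{1/e})$, with $M\geq N^{1/e}/\log N$, such that
\begin{equation}\label{E:moments}
\lim_{N\to\infty}\EE_{n\in[N]}F_N(n)^h=\prod_p\EE\,Y_p^h\qquad\text{for all }h\geq1.
\end{equation}

We have $Y_p=1+O(1/p)$ uniformly. We also have $\EE\,Y_p=1+O(1/p^2)$, because the $P_i(m)$ are distinct modulo $p$ for all but $O(1)$ residues $m$. So for large $p$, the mean and variance of $\log Y_p$ are $O(1/p^2)$. It follows that $Y:=\prod_pY_p$ converges almost surely, and that almost surely it vanishes only when a factor does. Only finitely many of the $Y_p$ can vanish. The probability that $Y=0$ is therefore the density $\rho$ of the inadmissible integers.

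The same estimates give $\EE\,Y_p^h\leq\exp(O(h/p))$ for all $p$, and $\EE\,Y_p^h\leq\exp(O(h^2/p^2))$ for $p>h$. So the partial products of $Y$ are bounded in every $L^h$, and the right side of (\ref{E:moments}) equals $\EE\,Y^h$. Moreover, $\EE\,Y^h\leq\exp(O(h\log\log(3h)))$, so the law of $Y$ is determined by its moments. Hence $F_N$ converges to $Y$ in distribution.

Fix $\epsilon>0$ and choose $\kappa>0$ such that $Y\leq\kappa$ with probability less than $\rho+\epsilon$. For large $N$, at most $(\rho+\epsilon)N$ integers $n\in[N]$ have $F_N(n)\leq\kappa$. These include all the inadmissible $n$. Indeed, for such $n$, a nonzero term in $F_N(n)$ requires some $n+P_i(m)$ to be a power of a bounded prime, so $F_N(n)\ll(\log N)^{k+1}/M$. Thus for all but $(\epsilon+o(1))N$ admissible $n\in[N]$, there are $\gg\kappa M/(\log N)^k$ values $m\in[M]$ at which all the $n+P_i(m)$ are prime powers.

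The pairs $(n,m)\in[N]\times[M]$ for which some $n+P_i(m)$ is a proper prime power number $O(MN^{1/2})$. By the large sieve, any square of side $M$ contains $O(M^{3/2}\log M)$ integral points of $\calZ$. See \cite[Theorem~3.4.4]{Ser08}, whose proof does not depend on the position of the square. So $[N]\times[M]$ contains $O(NM^{1/2}\log M)$ points of $\calZ$. Both counts are $o(NM/(\log N)^k)$, so these pairs exhaust the available values of $m$ for only $o(N)$ integers $n$. Since $\epsilon$ was arbitrary, the proposition follows.
\end{proof}

\subsection{A choice of elliptic curve}

\begin{lemma}\label{L:base}
Fix a type $\tau$. For almost all $T\in\calT_\tau$ with $\Sel_\tau(T)=1$, there is an integer $s$ such that $(T,s)$ is good.
\end{lemma}
\begin{proof}
We may fix the sign $\sigma$ of $T$. Choose $s_*\geq0$ with $s_*\in s_p+W\ZZ_p$ for all $p\in S$. Put
\[
n:=|T|/D,\qquad s:=s_*+Wm,\qquad P_i(m):=\sigma c_i^3(s_*+Wm)^6/D.
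\]
Then $T+z_i^3=\sigma D(n+P_i(m))$. The $P_i$ have integer coefficients, degree $6$ and distinct leading coefficients.

For $p\in S_0$, we have $p\nmid n$ and $p\mid P_i(m)$. For $p\in S_1$, we have $p\mid n$ and $p\nmid P_i(m)$. For $p\notin S$, the polynomial $\prod_i(n+P_i(m))$ has degree $6k<p$ modulo $p$. So $n$ is admissible. By Proposition~\ref{P:primes}, for almost all $T$ we can choose $m\geq1$ such that the numbers $p_i:=n+P_i(m)$ are prime and $(T,s)$ avoids the thin set of Lemma~\ref{L:Serre}.

The primes $p_i$ are distinct and lie outside $S$. None of them divides $T$, since it would then divide $s$ and hence every $T+z_j^3$. We also have $p_i\equiv n\pmod{28}$, so $\chi(p_i)=\chi(T/D)=-1$. This proves (a), and (c) follows from Lemma~\ref{L:Serre}.

To prove (b), take $\xi\in\Sel_2(E_{T,s})$. By Lemma~\ref{L:local}(\ref{L:local i}) and (\ref{L:local iii}), $\xi$ is unramified outside $S\cup\{p_1,\dots,p_k\}$. Each $\eta_i$ is a unit outside $S\cup\{p_i\}$. By (\ref{E:uv}), Lemma~\ref{L:local}(\ref{L:local ii}) applies at $p_i$ with $\theta_1\equiv z_i$. Comparing with (\ref{E:eta valuations}), we find a product $\eta$ of some of the $\eta_i$ such that $\xi\eta\in U_\tau(T)$. For $p\in S$, Lemma~\ref{L:W} shows that $\eta$ is a square at $p$ and that $\xi\in\calI_p(\alpha_{T,s_p})$. Hence $\xi\eta\in\Sel_\tau(T)=1$.
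\end{proof}

\subsection{End of proof}

Let $\mathcal B$ be the set of integers $T$ for which no pair $(d^3T,s)$ is good. It is stable under multiplication by cubes. We must show that it has density $0$.

We first prove by induction on $b\geq0$ that, for every type $\tau$, the set
\[
\mathcal B_{\tau,b}:=\{T\in\mathcal B\cap\calT_\tau:\ \dim_{\FF_2}\Sel_\tau(T)\leq b\}
\]
has density $0$. The case $b=0$ is Lemma~\ref{L:base}. Let $b\geq1$, fix $\epsilon>0$, and take $\calQ$ as in Proposition~\ref{P:count}. Consider any $T\in\mathcal B_{\tau,b}-\mathcal B_{\tau,0}$ outside the exceptional set of that proposition. Some element of $\Sel_\tau(T)$ is nontrivial at some $q\in\calQ$. By Lemma~\ref{L:lower}, we have $-q^3T\in\mathcal B_{\tau',b-1}$, where $\tau'$ depends only on $\tau$ and $q$. For each of the finitely many $q$, this confines $T$ to a set of density $0$. So $\mathcal B_{\tau,b}$ has upper density at most $\epsilon$, which completes the induction.

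Proposition~\ref{P:count} also bounds $\dim_{\FF_2}\Sel_\tau(T)$ in terms of $\calQ$, outside a set of upper density at most $\epsilon$. Therefore $\mathcal B\cap\calT_\tau$ has density $0$ for every type $\tau$.

Finally, fix $\epsilon>0$. Let $S_0$ be the set of primes up to a large bound, and choose a prime $q\notin S_0$ with $\chi(q)=-1$. Outside a set of upper density at most $\epsilon$, every integer has the form $T=DT_1$, where $D$ lies in a fixed finite set of positive integers supported on $S_0$, and $T_1\neq\pm1$ is squarefree with no prime factor in $S_0\cup\{q\}$. If $\chi(T_1)=-1$, then $T\in\calT_{(S_0,\emptyset,D)}$. Otherwise, $q^3T\in\calT_{(S_0,\{q\},D)}$. Only finitely many types occur here, so $\mathcal B$ has upper density at most $\epsilon$. This proves Theorem~\ref{T:general}.\qed

\section{Proof of Theorems~\ref{T:main} and \ref{T:density}}\label{S:proof of main}

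For each $r\in\{2,3,4\}$, we will give integers $c_i$ satisfying (\ref{E:gap}) such that, for every good pair $(T,s)$, the curve $E=E_{T,s}$ satisfies
\begin{equation}\label{E:goal}
\delta(E(\QQ))=\Sel_2(E)\cong(\ZZ/2\ZZ)^r.
\end{equation}
Then $E$ has rank $r$, and $\Sha(E/\QQ)[2^\infty]=0$ by (\ref{E:descent}). Being a Serre curve, $E$ has no rational torsion. Its $2$-division field is the splitting field of $X^3+T$, which does not change when $T$ is multiplied by a nonzero cube. So Theorem~\ref{T:density} will follow from Theorem~\ref{T:general}.

A Serre curve has $j\neq0,1728$, so its $j$-invariant determines its $2$-division field. Infinitely many such fields occur in Theorem~\ref{T:density}. This gives Theorem~\ref{T:main} for $r\geq2$, and the cases $r\leq1$ were explained in \S\ref{SS:earlier}.

Our rational points all arise in one way. For a nonzero $\gamma=a+b\theta+c\theta^2\in A_T$, we have
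\begin{equation}\label{E:adjoint}
\gamma^\#:=\Nm(\gamma)/\gamma=(a^2+Tbc)-(ab+Tc^2)\theta+(b^2-ac)\theta^2.
\end{equation}
Write $\alpha=\alpha_{T,s}$, and suppose that $\gamma^\#+w^2\alpha\in\QQ$ for some $w\in\QQ^\times$. Then
\[
\big((a^2+Tbc)/w^2,\ \Nm(\gamma)/w^3\big)
\]
is a point of $E(\QQ)$ with $x-\alpha=\gamma^\#/w^2$. Its image under $\delta$ is $\gamma^\#$. The map $\gamma\mapsto\gamma^\#$ is multiplicative, and $(z_i-\theta)^\#=\eta_i$. Below, $e_1,e_2,\dots$ are the elementary symmetric functions of $z_1,\dots,z_k$.

\subsection{Rank 2 case}\label{SS:rank 2}

For $k=3$, condition (\ref{E:gap}) says that $e_1=0$. Then (\ref{E:uv}) gives $u=T+e_3$ and $v=e_2$. Take
\[
\gamma=(z_1-\theta)(z_2-\theta)=z_1z_2+z_3\theta+\theta^2.
\]
By (\ref{E:adjoint}), the coefficients of $\theta$ and $\theta^2$ in $\gamma^\#$ are $-(e_3+T)=-u$ and $z_3^2-z_1z_2=-v$. So $\gamma^\#+\alpha\in\QQ$. Permuting the indices, we conclude that
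\begin{equation}\label{E:two points}
\eta_1\eta_2,\ \eta_1\eta_3\in\delta(E(\QQ)).
\end{equation}

Now let $(c_1,c_2,c_3)=(1,2,-3)$, and put $p=p_1$. We have $A_T\otimes\QQ_p=\QQ_p\times A'$, where $\theta\equiv z_1$ in the first factor. By (\ref{E:eta valuations}), $\langle\eta_1,\eta_2\rangle_p$ is the Legendre symbol of $\Nm_{A'/\QQ_p}(\eta_2)$. Since $\Nm(\eta_2)$ is a square, this is also the Legendre symbol of the first component of $\eta_2$. Thus
\[
\langle\eta_1,\eta_2\rangle_p=\legendre{z_1^2+z_1z_2+z_2^2}{p}=\legendre{7s^4}{p}=-1.
\]
By Lemma~\ref{L:images}(\ref{L:images i}), the classes $\eta_1$ and $\eta_2$ cannot both lie in $\Sel_2(E)$. So $\Sel_2(E)$ is a proper subgroup of $\langle\eta_1,\eta_2,\eta_3\rangle$. With (\ref{E:two points}), this proves (\ref{E:goal}) for $r=2$.

\subsection{Rank 3 case}

Let $(c_1,c_2,c_3)=(3,5,-8)$. We have $u=T-120s^6$ and $v=-(7s^2)^2$, and (\ref{E:two points}) still holds. Take
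\[
\gamma=(z_1-\theta)(z_2-\theta)(z_3-\theta)=u-v\theta.
\]
Then (\ref{E:adjoint}) gives $\gamma^\#=u^2+v\alpha$, so $\gamma^\#+(7s^2)^2\alpha\in\QQ$. Hence $\delta(E(\QQ))$ also contains $\eta_1\eta_2\eta_3$. It therefore contains $\eta_1$, $\eta_2$ and $\eta_3$, and condition (b) proves (\ref{E:goal}) for $r=3$.

\subsection{Rank 4 case}

Let
\[
(c_1,c_2,c_3,c_4)=(5200,\ 4224,\ 3120,\ -4095).
\]
We have $\sum_ic_i=8449$ and $\sum_ic_i^2=71385601=8449^2$. So $e_2=0$, which is condition (\ref{E:gap}) for $k=4$. From (\ref{E:uv}), we find that $u=e_1T+e_4$ and $v=T+e_3$. The sums of three of the $c_i$ are
\[
3249=57^2,\qquad 4225=65^2,\qquad 5329=73^2,\qquad 12544=112^2.
\]

Fix an index $i$, and let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the three $z_j$ with $j\neq i$. Then $\sigma_1$ is a nonzero square. The equation $e_2=0$ gives $\sigma_2=-\sigma_1z_i$. Take
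\[
\gamma=\prod_{j\neq i}(z_j-\theta)=(T+\sigma_3)-\sigma_2\theta+\sigma_1\theta^2.
\]
By (\ref{E:adjoint}), the coefficients of $\theta$ and $\theta^2$ in $\gamma^\#$ are
\begin{align*}
\sigma_2(T+\sigma_3)-T\sigma_1^2&=-\sigma_1\big((\sigma_1+z_i)T+z_i\sigma_3\big)=-\sigma_1u,\\
\sigma_2^2-\sigma_1(T+\sigma_3)&=-\sigma_1(T+\sigma_3+z_i\sigma_2)=-\sigma_1v.
\end{align*}
So $\gamma^\#+\sigma_1\alpha\in\QQ$, and $\delta(E(\QQ))$ contains $\prod_{j\neq i}\eta_j$. Modulo squares, the product of any three of these four classes is a single $\eta_j$, and each $\eta_j$ arises in this way. Hence $\delta(E(\QQ))$ contains $\eta_1,\dots,\eta_4$, and condition (b) proves (\ref{E:goal}) for $r=4$.\qed

\end{document}
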